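# Size-Independent Bounds on Level Statistics in Quantum Hall Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** The level statistics of a Landau band broadened by a Gaussian random potential are studied analytically. Ono, Ohtsuki and Kramer found numerically that these statistics become independent of the system size at the band center. Here bounds uniform in the size are proved for every Landau index, every correlation length including zero, and every bounded range of energies, with no assumption about localization. A window holding $t$ levels on average holds two or more with probability $O(t^2)$, and it is empty with probability at most $e^{-ct}$. As a consequence, the unfolded spectrum at the band center converges, along subsequences of sizes, to a simple stationary point process of unit density whose spacing distribution decays at least exponentially. The uniqueness of this limit and the value of the localization length exponent are not determined.

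## 1. Introduction

The energy levels of a disordered conductor reflect the nature of its wave functions. Localized states give Poisson statistics, and metallic states give the statistics of random matrix theory. A third, size-independent kind of statistics is expected at the transition between them [1,2].

Ono, Ohtsuki and Kramer [3] examined this picture in the quantum Hall regime. They diagonalized matrices of dimension up to 800 for the two lowest Landau bands, with potential ranges up to twice the magnetic length. Several spectral statistics obeyed a common scaling law, and the statistics at the band center did not depend on the size. They fitted the critical spacing distribution to

$$P(t)=At^{\beta}\exp(-Bt^{2-\gamma}),\tag{1.1}$$

a form suggested by the theory of Kravtsov *et al.* [4]. Batsch and Schweitzer [5] later found a simple exponential tail, with a decay rate of about 4.1. Klesse and Metzler [6] found a number variance linear in the window length. These results, reviewed in ref. [7], are numerical or rest on scaling assumptions.

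Rigorous results at the critical energy are much weaker. Wegner [8] calculated the density of states of the lowest band with white noise. Hupfer, Leschke and Warzel [9] bounded it from above for general bands and Gaussian potentials. Both results concern only the mean number of levels. They allow the levels to gather in large degenerate clusters separated by large gaps, in which case no critical spacing distribution would survive the limit of infinite size.

For lattice models, clustering is excluded by Minami's estimate [10,11], and Poisson statistics are understood in detail in the localized regime [10,12]. The proofs use the fact that a site energy is a perturbation of rank one. Perturbations of higher rank can produce multiple levels [13]. For continuum alloy models, Dietlein and Elgart [14] obtained a substitute for Minami's estimate at low energies, which is logarithmic in the spacing. Large gaps have been controlled uniformly in the size for Wigner matrices [15]. In a Landau band a local bump of the potential has full rank, and localization cannot be used at the band center. To my knowledge, no size-independent bound on either end of the spacing distribution has been proved there.

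In this paper both ends are bounded for the model of ref. [3]. Section 2 shows that a local perturbation moves only a few levels past a given energy, even in an ensemble biased toward unusual level counts. Section 3 derives two-sided exponential bounds on the number of levels in a window. Section 4 proves Minami's estimate with the optimal powers of the volume and the window length. Section 5 applies these results to the spacing distribution and the critical statistics.

## 2. Model and Formulation

### 2.1 Hamiltonian

The magnetic length and the strength of the potential are set to one. The sample is the torus $\Lambda=\mathbb R^2/L\mathbb Z^2$ with $L^2=2\pi N$ and $N\ge2$. The $n$-th Landau level is a space $\mathcal H$ of dimension $N$. Its elements are regarded as functions on the plane with magnetic periodic boundary conditions.

Let $g_\tau(y)=(2\pi\tau)^{-1}e^{-|y|^2/2\tau}$, with $g_0=\delta$. For a correlation length $s\ge0$, put $\tau_0=s^2/2$ and $g=g_{\tau_0}$. With $W$ a real white noise on $\Lambda$, the model is

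$$V=g*W,\qquad \langle\psi,H\psi'\rangle=\int_\Lambda V\,\bar\psi\,\psi'\qquad(\psi,\psi'\in\mathcal H).\tag{2.1}$$

The covariance of $V$ is the periodization of $g_{s^2}$, as in ref. [3].

For a Hermitian matrix $X$, let $\mathcal N(X)$ be the number of its nonpositive eigenvalues. Let $N_I(X)$ be the number of its eigenvalues in $I=(E_-,E_+]$, and write $N_I=N_I(H)$. The levels $E_1\le\dots\le E_N$ of $H$ are unfolded by

$$\hat E_j=\bar N(E_j),\qquad \bar N(E)=\mathbb E\,\mathcal N(H-E).$$

Positive constants $c,C$ may change from line to line. They depend only on $n$, $s$ and, where it appears, an energy cutoff $E_*$. They never depend on $N$.

### 2.2 Local perturbations

For a function $h$ with Gaussian decay and $x\in\Lambda$, put $h^x(y)=\sum_{\omega\in L\mathbb Z^2}h(y-x+\omega)$. Replacing $W$ by $W+ah^x$ replaces $H$ by $H+aT_x(h)$, where

$$\langle\psi,T_x(h)\psi\rangle=\int_{\mathbb R^2}(g*h)(y-x)|\psi(y)|^2dy,\qquad \int_\Lambda T_x(h)\,dx=\Big(\int h\Big)\mathbf 1 .\tag{2.2}$$

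Let $\phi_m$, $m\ge0$, be the normalized angular momentum eigenfunctions of the $n$-th level in the plane. Let $\phi_m^x$ be their magnetic translates to $x$, and $e_m^x\in\mathcal H$ the magnetic periodizations of these. Every $\psi\in\mathcal H$ has the expansion $\psi=\sum_m\langle e_m^x,\psi\rangle\phi_m^x$. Apart from a gauge factor, this is a Fourier series on each circle about $x$. Hence for radial $h$,

$$T_x(h)=\sum_m\sigma_m(h)\,|e_m^x\rangle\langle e_m^x|,\qquad \sigma_m(h)=\int(g*h)|\phi_m|^2 .\tag{2.3}$$

The $\phi_m$ are matrix elements of the oscillator displacement operator [16]. With $z=|y|^2/2$, normal ordering gives

$$2\pi\sum_m v^m|\phi_m(y)|^2=e^{(v-1)z}\sum_{k=0}^n\binom nk v^{n-k}\frac{(1-v)^{2k}z^k}{k!}.\tag{2.4}$$

Integrating against $g_\tau$, we find that $p_m(\tau)=\int g_\tau|\phi_m|^2$ satisfies

$$2\pi\sum_m p_m(\tau)v^m=\frac{(v+\tau(1-v))^n}{(1+\tau(1-v))^{n+1}} .$$

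Fix $\alpha>0$ by $(\tau_0+2)(e^\alpha-1)=1/4$. The denominator stays away from zero when $|v|\le e^\alpha$ and $\tau$ lies in a complex neighborhood of $[0,\tau_0+2]$. In that neighborhood $p_m$ is analytic, and Cauchy's estimate gives

$$|p_m(\tau)|\le Ce^{-\alpha m}.\tag{2.5}$$

We use a sequence of bumps of increasing size. Put $\kappa=\alpha/4$ and

$$w_k(y)=\min\{1,\exp(2^k-\kappa|y|^2)\},\qquad T_k=T_x(w_k),\qquad \delta_k=2e^{-2^k}\qquad(k\ge0).$$

Then $0<T_k\le T_{k+1}$. Also $\|w_k^x\|_{L^2(\Lambda)}\le C2^k$, because $\|w_k^x\|_\infty$ and $\int w_k$ are both $O(2^k)$.

**Lemma 1.** We have $\sigma_m(w_k)\ge ce^{-\alpha m/2}$. Moreover, there is an integer $r=r(n,s)$ such that

$$T_k\le\delta_kT_{k+1}+F_k,\qquad F_k\ge0,\qquad \operatorname{rank}F_k\le r2^k .$$

*Proof.* The probability density $g*|\phi_m|^2$ has second moment $2(m+n+1)+s^2$. Since $w_k\ge e^{-\kappa|y|^2}$, Jensen's inequality gives the first assertion.

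Let $\chi$ be the indicator of the disc $\kappa|y|^2\le2^{k+1}$. Then

$$w_k\le\chi+e^{-2^k}w_{k+1},\qquad \chi\le2\pi e^{2^k/\kappa}g_1 .$$

By (2.5), $\sigma_m(\chi)\le C\exp(2^k/\kappa-\alpha m)$. If $r$ is large and $m\ge r2^k$, this is at most $e^{-2^k}\sigma_m(w_{k+1})$. Thus $\sigma_m(w_k)\le\delta_k\sigma_m(w_{k+1})$ for these $m$. Take for $F_k$ the terms $m<r2^k$ in (2.3). ∎

### 2.3 Roots and averaging

For $T>0$, call the eigenvalues $a_1\ge\dots\ge a_N$ of $-T^{-1/2}XT^{-1/2}$ the *roots of $X$ along $T$*. By Sylvester's law of inertia, $\mathcal N(X+aT)=\#\{j:a_j\ge a\}$. The number of roots along $T_k$ in $[-1,1)$ is the spectral shift

$$Z_k(X)=\mathcal N(X-T_k)-\mathcal N(X+T_k),\qquad Z_k\le Z_{k+1}\le N .$$

Put $R_k=r2^{k+1}$. Lemma 1 and interlacing give, for any $K>0$,

$$\mathcal N(X-KT_k)-\mathcal N(X+KT_k)\le R_k+\mathcal N(X-K\delta_kT_{k+1})-\mathcal N(X+K\delta_kT_{k+1}).\tag{2.6}$$

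Let $E_j(a)$ and $\psi_j(a)$ be the ordered eigenvalues and normalized eigenvectors of $X+aT$, and let $a_j(E)$ be the roots of $X-E$ along $T$. The increasing functions $E_j(a)$ and $a_j(E)$ are inverse to each other, and $E_j'=\langle\psi_j,T\psi_j\rangle$ almost everywhere. For $f\ge0$ this gives the spectral averaging formula [17]

$$\int f(a)\,1_I(E_j(a))\,\langle\psi_j,T\psi_j\rangle\,da=\int_I f(a_j(E))\,dE .\tag{2.7}$$

The Cameron–Martin formula reads

$$\mathbb Ef(H+aT_x(h))=\mathbb E\big[f(H)\,e^{aW(h^x)-a^2\|h^x\|^2/2}\big].$$

Integrate it over $|a|\le1/M$, and use $\cosh\ge1$ and $2e^{-1/2}>1$. For $f\ge0$ and $M\ge\|h^x\|$ the result is

$$\mathbb Ef(H)\le M\,\mathbb E\int_{-1/M}^{1/M}f(H+aT_x(h))\,da .\tag{2.8}$$

### 2.4 Biased ensembles

Put $\lambda_0=1/(64r)$. A *bias* is a weight

$$\Phi(H)=\exp\{\lambda[\mathcal N(H+A_1)-\mathcal N(H+A_2)]\},\qquad|\lambda|\le\lambda_0,$$

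where $A_1,A_2$ are arbitrary nonrandom Hermitian matrices. The biased ensemble is $d\mu=\Phi\,d\mathbb P/\mathbb E\Phi$. For a third nonrandom Hermitian matrix $A$, put

$$Y_k=\max\{Z_k(H+A),Z_k(H+A_1),Z_k(H+A_2)\},\qquad \Psi(y)=ye^{2\lambda_0y}.$$

By monotonicity of $\mathcal N$,

$$\Phi(H+aT_k)\le e^{2\lambda_0Y_k}\Phi(H)\qquad(|a|\le1).\tag{2.9}$$

Decay of singular values is known to control energy integrals of the spectral shift [18]. We need control at a fixed energy and under a bias.

**Lemma 2.** There is $k_0=k_0(n,s)$ such that, for every bias and all $x$ and $A$,

$$\mu\big(Z_k(H+A)>R_k\big)\le e^{-2^k/2}\quad(k\ge k_0),\qquad \mathbb E_\mu\Psi(Y_0)\le C .$$

*Proof.* Fix the bias, and let $q_k$ be the supremum of the probability in question over $x$ and $A$. If $Z_k(H+A)>R_k$, then by (2.6) the matrix $H+A$ has a root along $T_{k+1}$ in $[-\delta_k,\delta_k]$. Let $f$ be $\Phi$ times the indicator of the latter event. Apply (2.8) along $T_{k+1}$, with $M=C2^k\ge4$.

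The integrand $f(H+aT_{k+1})$ vanishes unless $a$ is within $\delta_k$ of a root of $H+A$. Such a root lies in $(-1,1)$, since $1/4+2/e<1$. The contributing values of $a$ therefore have measure at most $2\delta_kY_{k+1}$. With (2.9) we obtain

$$q_k\le C2^ke^{-2^k}\sup_{x,A}\mathbb E_\mu\Psi(Y_{k+1}).$$

For $j>k$ we have $\mu(Y_{k+1}>R_j)\le\mu(Y_j>R_j)\le3q_j$. The choice of $\lambda_0$ gives $\Psi(R_{j+1})\le32r\,e^{2^j/4}$ for every $j$. Hence

$$\mathbb E_\mu\Psi(Y_{k+1})\le\Psi(R_{k+1})+3\sum_{j>k}\Psi(R_{j+1})q_j\le C\Big(e^{2^k/4}+\sum_{j>k}e^{2^j/4}q_j\Big).\tag{2.10}$$

We now argue by downward induction on $k$. The induction can start because $q_j=0$ once $R_j\ge N$. Suppose $q_j\le e^{-2^j/2}$ for all $j>k$. Then the last sum in (2.10) is at most 2, so $q_k\le C2^ke^{-3\cdot2^k/4}$. This is at most $e^{-2^k/2}$ for $k\ge k_0$, with $k_0$ independent of $N$ and of the bias.

The second assertion follows from (2.10) at $k=k_0$, since $Y_0\le Y_{k_0+1}$. ∎

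## 3. Number of Levels in a Window

**Theorem 1.** For every interval $I\subset[-E_*,E_*]$ and $0\le\lambda\le\lambda_0$,

$$cN|I|\le\mathbb EN_I\le CN|I|,\qquad \mathbb Ee^{\lambda N_I}\le e^{C\lambda N|I|},\qquad \mathbb Ee^{-\lambda N_I}\le e^{-c\lambda N|I|}.\tag{3.1}$$

The upper bounds on $\mathbb EN_I$ and $\mathbb Ee^{\lambda N_I}$ hold for all bounded intervals of the real line.

Writing $t=\mathbb EN_I$, Markov's inequality then gives

$$\mathbb P(N_I=0)\le e^{-ct},\qquad \mathbb P(ct\le N_I\le Ct)\ge1-2e^{-ct}.\tag{3.2}$$

For the bias $\Phi=e^{\lambda N_I}$ we have $\frac d{d\lambda}\log\mathbb Ee^{\lambda N_I}=\mathbb E_\mu N_I$. It is therefore enough to show that $cN|I|\le\mathbb E_\mu N_I\le CN|I|$ for $|\lambda|\le\lambda_0$. This reduction is familiar from concentration by size biasing [19].

From now on $T=T_x(w_0)$ and $\bar w=\int w_0$.

### 3.1 Upper bound

We prove a more general statement, which is needed in §4. For every bias, every nonrandom Hermitian $A$ and every $I$,

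$$\mathbb E_\mu N_I(H+A)\le CN|I| .\tag{3.3}$$

By (2.2), $\bar wN_I(H+A)=\int_\Lambda\operatorname{Tr}[T1_I(H+A)]\,dx$. For each $x$, apply (2.8), (2.9) and (2.7) in this order. This gives

$$\mathbb E_\mu\operatorname{Tr}[T1_I(H+A)]\le C\int_I\mathbb E_\mu\Psi(Y_0)\,dE,$$

where $Y_0$ is formed with $A-E$ in place of $A$. By Lemma 2 the right side is at most $C|I|$. Integration over $x$ proves (3.3).

### 3.2 Lower bound

Let $\Phi=e^{\lambda N_I}$, so that $d\mu/d\mathbb P\le e^N$. Let $\bar\mu$ be the law under which the disorder has distribution $\mu$ and $x$ is independent and uniform on $\Lambda$.

*Step 1: the bias does not make the local disorder large.* If $|h(y)|\le Be^{-c|y|^2}$, then

$$\mathbb E_{\bar\mu}|W(h^x)|^2\le CB^2 .\tag{3.4}$$

To see this, we may assume that $h$ is real. In a Fourier basis,

$$Q=\int_\Lambda W(h^x)^2dx=\sum_i\ell_iG_i^2,$$

where the $G_i$ are independent standard normal variables under $\mathbb P$. Here $0\le\ell_i\le\ell:=CB^2$ and $\sum_i\ell_i\le CB^2N$. Thus $\mathbb Ee^{Q/4\ell}\le\exp(\sum_i\ell_i/2\ell)$. Jensen's inequality gives $\mathbb E_\mu Q\le4\ell N+2\sum_i\ell_i$, which proves (3.4).

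*Step 2: there is a root of moderate size.* Put $e=e_0^x$. The overlap of $\phi_0$ with its magnetic translate by $\omega$ has modulus $e^{-|\omega|^2/4}$. Since $N\ge2$,

$$\|e\|^2\ge1-\sum_{k\in\mathbb Z^2\setminus0}e^{-\pi|k|^2}>4/5 .$$

By (2.3), $T\ge\sigma_0(w_0)|e\rangle\langle e|$. Therefore $\|T^{1/2}e\|\ge c$ and $\|T^{-1/2}e\|\le C$.

Put $h_m=g*(\bar\phi_m\phi_0)$. Equation (2.4) at $v=e^\alpha$ and at $v=0$ shows that $|h_m(y)|\le Ce^{-\alpha m/2}e^{-c|y|^2}$. Unfolding the integral (2.1) onto the plane and expanding $\psi$ gives

$$\langle\psi,He\rangle=\sum_m\langle\psi,e_m^x\rangle\,W(h_m^x).$$

By the Schwarz inequality and (2.3),

$$\|T^{-1/2}He\|^2\le U_x^2:=\sum_m\frac{|W(h_m^x)|^2}{\sigma_m(w_0)} .$$

Lemma 1 and (3.4) give $\mathbb E_{\bar\mu}U_x^2\le C\sum_me^{-\alpha m/2}\le C$.

Now test the Hermitian matrix $T^{-1/2}(E-H)T^{-1/2}$ on the vector $T^{1/2}e$. It follows that, for every $E\in I$, the matrix $H-E$ has a root along $T$ of modulus at most $C(U_x+E_*)$.

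*Step 3: moving to that root costs a bounded factor.* By Steps 1 and 2 there is a constant $K$ such that the following holds with $\bar\mu$-probability at least $3/4$:

(i) $|W(w_0^x)|\le K$, and for every $E\in I$ the matrix $H-E$ has a root along $T$ in $[-K,K]$.

Fix $k\ge k_0$ with $K\delta_k\le1$ and $2e^{-2^k}\le1/4$. By Lemma 2, the following also has probability at least $3/4$:

(ii) $Z_{k+1}(H-E_\pm)\le R_{k+1}$.

Since $T\le T_k$, inequality (2.6) and (ii) imply $|N_I(H+aT)-N_I(H)|\le2(R_k+R_{k+1})$ for $|a|\le K$. Hence $\Phi(H+aT)\ge c\,\Phi(H)$ for these $a$.

Let $\mathcal G_x$ be the event that (i) and (ii) both hold. For $f\ge0$ and $|a|\le K$, the Cameron–Martin formula gives

$$\mathbb Ef(H)=\mathbb E\big[f(H+aT)\,e^{-aW(w_0^x)-a^2\|w_0^x\|^2/2}\big]\ge c\,\mathbb E\big[1_{\mathcal G_x}f(H+aT)\big].$$

Take $f=\Phi\operatorname{Tr}[T1_I(H)]$, average over $|a|\le K$, and use (2.7) and (i). We obtain

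$$\mathbb E_\mu\operatorname{Tr}[T1_I(H)]\ge c|I|\,\mu(\mathcal G_x).$$

The average of $\mu(\mathcal G_x)$ over $x$ is at least $1/2$. Integration over $x$ gives $\mathbb E_\mu N_I\ge cN|I|$, which completes the proof of Theorem 1. ∎

## 4. Two Level Correlation Function

The integral of the two level correlation function over $I\times I$, without the self-correlation, is the second factorial moment of $N_I$.

**Theorem 2.** For every bounded interval $I\subset\mathbb R$,

$$\mathbb E[N_I(N_I-1)]\le C(N|I|)^2 .\tag{4.1}$$

The proof uses two local perturbations. The bump $T$ moves a level across $I$, and a second perturbation splits a close pair of roots. Splitting by a local perturbation is also the idea of ref. [14]. Here it is applied to the roots instead of the levels, and its effect is measured by convexity. This avoids any loss of powers of $N$.

### 4.1 A perturbation that splits pairs

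Put $\Pi=|e_n^x\rangle\langle e_n^x|/2\pi$. Then $\langle\psi,\Pi\psi\rangle=|\psi(x)|^2$, and the coefficients of $\Pi$ in the form (2.3) are $p_m(0)$.

Let $\theta=1/(2\bar w)$, and call $\psi$ *visible at $x$* if $|\psi(x)|^2\ge\theta\langle\psi,T\psi\rangle$. By (2.2), the points where a normalized $\psi$ is not visible carry at most half of $\int_\Lambda|\psi|^2$. Since $\Pi\le CT$,

$$\int_\Lambda\langle\psi,T\psi\rangle\,1(\psi\text{ visible at }x)\,dx\ge c .\tag{4.2}$$

**Lemma 3.** There is a real radial function $h$ with Gaussian decay, independent of $N$, with the following property. The matrices

$$D=T_x(h),\qquad \tilde D=T^{-1/2}DT^{-1/2},\qquad \tilde\Pi=T^{-1/2}\Pi T^{-1/2}$$

satisfy $\|\tilde D-\tilde\Pi\|_1\le\theta/4$ and $\|\tilde D\|_1\le C$ in trace norm.

*Proof.* Consider the Banach space of sequences with norm $\sum_m|y_m|/\sigma_m(w_0)$. By (2.5) and Lemma 1, the map $\tau\mapsto p(\tau)=(p_m(\tau))_m$ into this space is analytic near $[0,\tau_0+2]$. A bounded functional that annihilates $p(\tau)$ for $\tau_0+1\le\tau\le\tau_0+2$ therefore annihilates $p(0)$.

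By the Hahn–Banach theorem, $p(0)$ is within $\theta/4$ of a finite real combination of these $p(\tau)$. Since $\sigma_m(g_{\tau-\tau_0})=p_m(\tau)$, the same combination of the Gaussians $g_{\tau-\tau_0}$ defines $h$. Finally, (2.3) implies $\|T^{-1/2}e_m^x\|^2\le1/\sigma_m(w_0)$, so the sequence norm dominates the trace norm. ∎

Suppose that $\psi$ is visible at $x$, and consider any plane (two-dimensional subspace) containing $T^{1/2}\psi$. The compression of the rank one matrix $\tilde\Pi$ to this plane has one eigenvalue equal to 0 and one at least $\theta$. The compression of $\tilde D$ therefore has eigenvalues at least $\theta/2$ apart.

**Lemma 4.** Let $B$ be Hermitian, and let $a_1(b)\ge\dots\ge a_N(b)$ be the eigenvalues of $B-b\tilde D$. Fix $j$ and $\varepsilon>0$. Let $\mathcal B$ be the set of $b\in\mathbb R$ satisfying both of the following:

- $a_j(b)-a_{j+1}(b)\le\varepsilon$;
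- on some plane spanned by orthonormal eigenvectors for $a_j(b)$ and $a_{j+1}(b)$, the compression of $\tilde D$ has eigenvalues at least $\theta/2$ apart.

Then $|\mathcal B|\le32\,\varepsilon\|\tilde D\|_1/\theta^2$.

*Proof.* By Ky Fan's principle [20], $S(b)=a_1(b)+\dots+a_j(b)$ is the maximum of the trace of $B-b\tilde D$ over subspaces of dimension $j$. Thus $S$ is convex, with $|S'|\le\|\tilde D\|_1$.

Let $b\in\mathcal B$ and $y>0$. Let $v_-$ and $v_+$ be the lower and upper eigenvectors of the compression. As trial subspaces take the first $j-1$ eigenvectors at $b$, together with $v_-$ for $S(b+y)$ and with $v_+$ for $S(b-y)$. Adding the two resulting bounds gives

$$S(b+y)+S(b-y)-2S(b)\ge y\theta/2-\varepsilon .$$

For $y=4\varepsilon/\theta$ the right side equals $\varepsilon$. The left side is nonnegative for all $b$, and its integral over $\mathbb R$ is $y^2[S'(\infty)-S'(-\infty)]\le2y^2\|\tilde D\|_1$. ∎

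### 4.2 Motion of the roots across the window

Let $a_j(E)$ be the eigenvalues of $B(E)=T^{-1/2}(E-X)T^{-1/2}$, that is, the roots of $X-E$ along $T$. Their total motion across $I$ is measured by the scattering phase

$$\Theta(X)=\sum_j\big[\arctan a_j(E_+)-\arctan a_j(E_-)\big].$$

All terms of this sum are positive. The phase has two other expressions:

$$\Theta(X)=\int_{\mathbb R}N_I(X+aT)\,\frac{da}{1+a^2}=\int_I\operatorname{Tr}\big[T^{-1}(1+B(E)^2)^{-1}\big]\,dE .\tag{4.3}$$

The first holds because $E_j(a)\in I$ exactly when $a_j(E_-)<a\le a_j(E_+)$. The second follows by differentiating $\operatorname{Tr}\arctan B(E)$.

Suppose that $-T\le X'-X\le T$. The corresponding matrices satisfy $\|B'-B\|\le1$, so $\|(B+i)u\|\le2\|(B'+i)u\|$ for all $u$. Hence $(1+B'^2)^{-1}\le4(1+B^2)^{-1}$, and

$$\Theta(X')\le4\Theta(X).\tag{4.4}$$

### 4.3 Proof of Theorem 2

We may assume $N|I|\le1$. The general case follows by subdividing $I$ and applying Minkowski's inequality to $N_I$.

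Choose the eigenvectors $\psi_j$ measurably, and put

$$f_x(H)=(N_I-1)_+\sum_{j:E_j\in I}\langle\psi_j,T\psi_j\rangle\,1(\psi_j\text{ visible at }x).$$

By (4.2), $N_I(N_I-1)\le C\int_\Lambda f_x\,dx$. Choose a constant $M\ge\max\{4,4\|\tilde D\|,\|w_0^x\|,\|h^x\|\}$. Two applications of (2.8) give

$$\mathbb Ef_x(H)\le M^2\,\mathbb E\iint_{|a|,|b|\le1/M}f_x(H+aT+bD)\,da\,db .\tag{4.5}$$

On this square $-T\le aT+bD\le T$. Therefore

$$N_I(H+aT+bD)\le\mathcal M:=\mathcal N(H-E_+-T)-\mathcal N(H-E_-+T).$$

Perform the integral over $a$ by (2.7). It becomes an integral over $E\in I$ and a sum over the roots $a_j(E,b)$ of $H+bD-E$ along $T$. These roots are the eigenvalues of $T^{-1/2}(E-H)T^{-1/2}-b\tilde D$.

Fix $E$. An index $j$ contributes only if $|a_j(E,b)|\le1/4$ for some $|b|\le1/M$. Then $|a_j(E,0)|\le1/2$ by Weyl's inequality. So at most $Z_0(H-E)\le\mathcal M$ indices contribute.

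Fix such a $j$. Suppose that $b$ contributes, and put $H'=H+a_j(E,b)T+bD$. The $j$-th level of $H'$ equals $E$. Since $N_I(H')\ge2$, a neighboring level, with index $j'=j\pm1$, equals some $E'\in I$.

The $j'$-th root of $H'-E'$ is zero, while the $j'$-th root of $H'-E$ is $a_{j'}(E,b)-a_j(E,b)$. By the definition of $\Theta$ and by (4.4),

$$\arctan|a_{j'}(E,b)-a_j(E,b)|\le\Theta(H')\le4\Theta(H).$$

If $\Theta(H)\le1/4$, the two roots thus differ by at most $8\Theta(H)$. The eigenvector belonging to $a_j(E,b)$ can be taken proportional to $T^{1/2}\psi_j(H')$, and $\psi_j(H')$ is visible at $x$. Lemma 4, applied to each of the two neighbors, shows that the contributing values of $b$ have measure at most $C\Theta(H)$. If $\Theta(H)>1/4$, the same bound is trivial.

Together with $(N_I-1)_+\le\mathcal M$, these facts turn (4.5) into

$$\mathbb Ef_x(H)\le C|I|\,\mathbb E[\mathcal M^2\Theta(H)] .$$

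Now $\mathcal M^2\le Ce^{\lambda_0\mathcal M/3}$, and $e^{\lambda_0\mathcal M/3}$ is a bias. The first expression in (4.3), combined with (3.3) for $A=aT$, gives

$$\mathbb E[\mathcal M^2\Theta(H)]\le CN|I|\;\mathbb Ee^{\lambda_0\mathcal M/3}.$$

Finally, $\mathcal M\le N_I+Z_0(H-E_-)+Z_0(H-E_+)$. The last expectation is therefore bounded, by Hölder's inequality, Theorem 1, and Lemma 2 with $\lambda=0$. Thus $\mathbb Ef_x\le CN|I|^2$, and integration over $x$ proves (4.1). ∎

## 5. Level Spacing Distribution

### 5.1 Bounds at all sizes

As in ref. [3], spacings are collected from a region $J$ of the unfolded spectrum. Let $J\subset\bar N([-E_*,E_*])$ be an interval with $|J|\ge1$. Define a measure $P_J$ on $[0,\infty)$ by

$$P_J(\,\cdot\,)=\frac1{|J|}\,\mathbb E\,\#\{j<N:\ \hat E_j\in J,\ \hat E_{j+1}-\hat E_j\in\,\cdot\,\}.$$

The region may contain a few levels or a fixed fraction of the band.

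**Theorem 3.** The total mass of $P_J$ lies between $1-e^{-cN}$ and 1. For all $t>0$,

$$P_J([0,t])\le Ct,\qquad P_J([t,\infty))\le Ce^{-ct}.\tag{5.1}$$

*Proof.* Apply Theorem 1 with the cutoff $E_*+1$. The slope of $\bar N$ then lies between $cN$ and $CN$, on a range extending at least $cN$ beyond $J$ in the unfolded variable.

The mean number of levels in $J$ is $|J|$. If the highest level lies in $J$, then $(E_*,E_*+1]$ is empty, which has probability at most $e^{-cN}$. This proves the statement about the mass.

For small $t$, choose $O(|J|/t)$ overlapping intervals of length $3t$ so that every spacing counted by $P_J([0,t])$ lies in one of them. By Theorem 2 each interval contains $O(t^2)$ such spacings on average. This gives the first bound, which is trivial for larger $t$.

For the second bound we may assume $2\le t\le N$. Divide $J$ into at most $2|J|$ cells of length at most one. Each cell contains at most one level followed by a spacing of at least $t$. If it contains one, a fixed adjacent interval of length $\min(t-1,cN)\ge c't$ is empty. By (3.2), this has probability at most $e^{-c''t}$. ∎

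### 5.2 Critical distribution

Let $E^{(N)}$ be a bounded sequence of energies. The band center is $E^{(N)}=0$. Let $\xi_N$ be the point process formed by the numbers $\hat E_j-\bar N(E^{(N)})$. Convergence of point processes is meant in law, for the vague topology [21].

**Theorem 4.** Every sequence of sizes $N\to\infty$ has a subsequence along which $\xi_N$ converges to a stationary point process $\xi$ with the following properties.

1. It has unit density, it has no multiple points, and it is almost surely nonempty.
2. All moments of the number of points in a bounded interval converge to those of $\xi$.
3. For $J=\bar N(E^{(N)})+[0,1]$, the measures $P_J$ converge to the spacing distribution of $\xi$. This is a probability measure on $(0,\infty)$ with mean one, and it satisfies (5.1).
4. The limit is unchanged if $E^{(N)}$ is shifted by $o(1/L)$.

*Proof.* Consider first the process $\zeta_N$ formed by the numbers $N(E_j-E^{(N)})$. By Theorem 1, its counts in bounded intervals have uniformly bounded exponential moments. The processes are therefore tight. Along a subsequence they converge to a process $\zeta$, together with all moments of the counts.

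Adding a constant $\Delta$ to $W$ adds $\Delta$ to every level. The relative entropy of this shift is $\Delta^2L^2/2$. By Pinsker's inequality, the laws of $H$ and $H+\Delta$ differ in total variation by at most $|\Delta|L/2$. Taking $\Delta=u/N$ shows that $\zeta$ is stationary. Taking $\Delta=o(1/L)$ shows that $\zeta$ is unaffected by the shift in property 4.

By (3.1), the density $\rho$ of $\zeta$ lies between $c$ and $C$. By (3.2), $\zeta$ is almost surely nonempty. To exclude multiple points, cover a bounded interval by $O(1/t)$ intervals of length $t$, apply (4.1), and let $t\to0$.

Convergence of the mean counts gives

$$\bar N(E^{(N)}+u/N)-\bar N(E^{(N)})\to\rho u .$$

By monotonicity, this convergence is locally uniform in $u$. Hence $\xi_N$ converges to the dilation of $\zeta$ by $\rho$, and properties 1, 2 and 4 follow.

For property 3, sum a bounded continuous function of the following spacing over the points in $[0,1]$. This functional is almost surely continuous at $\xi$. It is also bounded by a multiple of the count, so its mean converges. The limit is the spacing distribution under the Palm measure of $\xi$, which has mean one by the Palm inversion formula [21]. The bounds (5.1) pass to the limit. ∎

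If a limiting distribution has the asymptotic form (1.1) at small and large $t$, Theorem 4 forces

$$\beta\ge0,\qquad\gamma\le1$$

for every Landau band and every potential range. The $\Delta_3$-statistic of a fixed window is almost surely continuous at $\xi$ and is bounded by the square of the count. Its mean therefore converges along the same subsequence.

Property 4 also restricts the scaling law of ref. [3]. Suppose that the mean of a bounded continuous local statistic tends to a nonconstant function of $EL^{1/\nu}$. Then $\nu\ge1$, since for $\nu<1$ every fixed value of this variable corresponds to $E=o(1/L)$. This last inequality is the known bound of Chayes, Chayes, Fisher and Spencer [22], here in a form for level statistics.

## 6. Summary and Discussion

Size-independent bounds have been proved for the level statistics of a disordered Landau band. They hold for all Landau indices and all correlation lengths, and they include the band center. In particular they cover the second Landau band with white noise, whose scaling was found to be anomalous in ref. [3]. That anomaly cannot come from an accumulation of degenerate levels or from a heavy tail of large spacings.

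The existence of size-independent critical statistics was inferred in ref. [3] from numerical data and a scaling hypothesis. Theorem 4 establishes it along subsequences without that hypothesis, and shows that no such limit is degenerate. The orders in (5.1) are those of the Poisson distribution, so they cannot be improved by an estimate that also covers a Poissonian regime. The exponential bound has the same form as the tail observed in ref. [5].

Several questions remain open. The limit in Theorem 4 has not been shown to be independent of the subsequence, of $n$, or of $s$. Nor has the limit at the band center been shown to differ from the Poisson and GUE processes. There is no matching lower bound on the tail, so the present results do not decide between a simple exponential and the faster decay proposed in ref. [4]. The value of $\nu$, and its apparent dependence on the potential range, are also not determined. These questions require information on the critical wave functions at large distances, whereas the arguments given here use only their local structure.
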